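\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
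\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\roman{enumi})}

\title{Degeneracy outside the middle degree of the cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the representations of a $p$-adic group that occur in the cohomology of an arbitrary Shimura variety, with coefficients in which $p$ is invertible. If such a representation has a degenerate Whittaker model attached to a nilpotent element $Y$, we show that it cannot occur further below the middle degree than the dimension of the fixed locus of $Y$ on the flag variety. For unitary groups at a split prime, this gives a vanishing range for every system of mod $\ell$ Hecke eigenvalues. We also prove that, below the middle degree, mod $\ell$ Betti numbers and the logarithm of the torsion in homology grow sublinearly along the congruence towers of level $N^m$. For compact Shimura varieties these results hold on both sides of the middle degree. The proof is geometric and uses no automorphic forms.
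\end{abstract}

\section{Introduction}
Let $(G,\mathcal{D})$ be a Shimura datum, and $\Sh_K$ the associated Shimura variety of level $K$ and dimension $d\ge 1$. We assume that the center of $G$ has the same split rank over $\Q$ and over $\mathbb{R}$; this puts no restriction on the derived group. Fix a prime $p$ and a compact open subgroup $K^p\subset G(\mathbb{A}_f^p)$. For a $\Z[1/p,\mu_{p^\infty}]$-algebra $\Lambda$, we obtain smooth representations of $G(\Q_p)$:
\[
 H^i_{\Sh}=\varinjlim_{K_p}H^i\bigl(\Sh_{K^pK_p}(\mathbb{C}),\Lambda\bigr),\qquad
 H^i_{\Sh,c}=\varinjlim_{K_p}H^i_c\bigl(\Sh_{K^pK_p}(\mathbb{C}),\Lambda\bigr).
\]

One expects that only small representations occur outside the middle degree. For the Lubin-Tate tower, a local counterpart of $\Sh_K$, no supercuspidal representation occurs there. This is due to Boyer and Faltings, and Y.~Mieda \cite{Mieda} gave a direct proof. Supercuspidality is not the right measure of size for other groups: the corresponding theorem for $\mathrm{GSp}_4$ \cite{Ito-Mieda} has to allow three degrees. The general problem is to find an invariant of a representation which controls its distance from the middle degree. In this paper we give such an invariant for Shimura varieties.

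Let $\g$ be the Lie algebra of $G(\Q_p)$, and $\Fl$ the flag variety over $\mathbb{C}_p$ that receives the Hodge-Tate period map. It has dimension $d$. A point $x\in\Fl$ is a parabolic subalgebra, whose nilradical we denote by $\n_x$. For $Y\in\g^*$ put
\[
 \Fl^Y=\{x\in\Fl\mid Y(\n_x)=0\}.
\]
If $\g^*$ is identified with $\g$, this is the zero locus of the vector field $Y$ on $\Fl$. Let $\nu$ be a cocharacter of $G_{\Q_p}$, with grading $\g=\bigoplus_j\g_j$, and assume that $Y$ vanishes on $\g_j$ for $j\neq 2$. Fix an isomorphism $\psi\colon\Q_p/\Z_p\cong\mu_{p^\infty}$. Then $\psi\circ Y\circ\log$ is a character of the group $\exp(\g_{\ge 2})$. We write $\Wh_{\nu,Y}$ for the functor of coinvariants with respect to this character. It is exact. For an irreducible complex representation $\pi$, every element $Y$ of a maximal orbit in the wave front set satisfies $\Wh_{\nu,Y}(\pi)\neq 0$ for a suitable $\nu$ (\cite{MW,Varma}).

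\begin{thm}[Theorem \ref{thm:Whittaker}]\label{thm:intro-Wh}
 We have $\Wh_{\nu,Y}(H^i_{\Sh})=0$ for $i<d-\dim\Fl^Y$, and $\Wh_{\nu,Y}(H^i_{\Sh,c})=0$ for $i>d+\dim\Fl^Y$.
\end{thm}

There is no assumption on the type of the Shimura datum or on the ramification of $G$ at $p$, and $\Lambda$ may be a field of any characteristic $\ell\neq p$.

Suppose that $G_{\Q_p}$ is the product of a split torus and groups $\Res_{F_v/\Q_p}\GL_{h_v}$, as happens for unitary groups at split primes. Then $\Fl$ is a product of Grassmannians $\mathrm{Gr}(a_\tau,h_v)$, indexed by the embeddings $\tau\colon F_v\to\mathbb{C}_p$. For a partition $\lambda=(\lambda_i)$, let $r(\lambda,a)$ be the sum of the $a$ largest terms in the union of the lists $\lambda_i-1,\lambda_i-3,\ldots,1-\lambda_i$. For a family $\boldsymbol\lambda=(\lambda^v)$ of partitions of the $h_v$, put $r(\boldsymbol\lambda)=\sum_{v,\tau}r(\lambda^v,a_\tau)$. Let $q_v$ be the cardinality of the residue field of $F_v$.

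\begin{thm}[Theorem \ref{thm:GL} ii)]\label{thm:intro-GL}
 In this situation, let $K=K^pK_p$ be neat with $K_p$ maximal, and let $\ell\neq p$. Let $\m$ be a maximal ideal of the spherical Hecke algebra of $\prod_v\GL_{h_v}(F_v)$ over $\overline{\F}_\ell$. Consider all ways of dividing its Satake parameters at each $v$ into strings $\{\alpha,q_v\alpha,\ldots,q_v^{k-1}\alpha\}$, and let $r(\m)$ be the maximum of $r(\boldsymbol\lambda)$, where $\boldsymbol\lambda$ records the lengths of the strings. Then
 \[
  H^i(\Sh_K,\overline{\F}_\ell)_\m=0\ \text{ for } i<d-r(\m),\qquad
  H^i_c(\Sh_K,\overline{\F}_\ell)_\m=0\ \text{ for } i>d+r(\m).
 \]
\end{thm}

Our main theorem (Theorem \ref{thm:main}) is uniform in $Y$, and $Y$ need not be nilpotent. It therefore also bounds the size of the whole cohomology. Fix an embedding $G\subset\GL_r$ over $\Q$, and let $K(N)\subset G(\mathbb{A}_f)$ be the principal congruence subgroup of level $N$.

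\begin{thm}[Theorem \ref{thm:growth}]\label{thm:intro-growth}
 Let $N\ge 2$. Put $A=\Z[1/N]$ if $N$ is a prime power, and $A=\Z$ otherwise. Put $M_m=\Sh_{K(N^m)}(\mathbb{C})$ and $v_m=[K(N):K(N^m)]$. There are constants $c,\delta>0$ such that
 \[
  \dim H_j(M_m,\F_\ell)\le c\,N^{-\delta m}v_m,\qquad
  \log\bigl\lvert H_j(M_m,A)_{\tors}\bigr\rvert\le c\,N^{-\delta m}v_m
 \]
 for all $m\ge 2$, all $j<d$ and all primes $\ell$ that are not invertible in $A$. If the Shimura variety is compact, the first bound holds for all $j\neq d$ and the second for all $j$.
\end{thm}

The components of $M_m$ above a given component of $M_2$ are mutually isomorphic. Hence the same bounds hold for the principal congruence subgroups $\Gamma(N^m)$ of the arithmetic group $\Gamma=G(\Q)_+\cap K(1)$, with $v_m$ replaced by $[\Gamma:\Gamma(N^m)]$. For cocompact $\Gamma$ and $N$ not a prime power, this proves two conjectures along these towers: L\"uck's approximation conjecture in positive characteristic \cite{Lueck}, and the conjecture of Bergeron and Venkatesh \cite[Conjecture 1.3]{BV} for trivial coefficients.

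We compare these statements with earlier work. The case $r(\m)=0$ of Theorem \ref{thm:intro-GL} is the vanishing theorem for the generic part of the cohomology. It was found by Caraiani and Scholze \cite{CS1,CS2}, and was extended to many other Shimura varieties in \cite{Koshikawa,HL,DHKZ,YZ}. For non-generic $\m$, Boyer \cite{Boyer} treated the Harris-Taylor varieties, and Koshikawa and Shin \cite{KS} formulated general predictions based on Arthur parameters. The number $r(\lambda,a)$ is the highest weight of an $\mathrm{SL}_2$ of type $\lambda$ on the $a$th exterior power, so our range is the one suggested by Arthur's conjectures. As for Theorem \ref{thm:intro-growth}, sublinear growth in higher rank is known in degree one \cite{Fraczyk,FMW}, and in degrees less than the $\Q$-rank \cite{ABFG}; the latter paper treats torsion as well. For $\mathrm{Sp}_{2g}(\Z)$ this means $j<g$, whereas our range is $j<g(g+1)/2$. Those papers allow more general sequences of subgroups than we do. Mod $p$ Betti numbers in $p$-power towers are governed by completed cohomology \cite{CE,Scholze-torsion,HJ}. We know of no earlier result covering all degrees for irreducible cocompact lattices of Hermitian type with $d\ge 2$.

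The outline of our proof is that of \cite{Mieda}: we discard a region which carries no cohomology of the given type, and apply Artin vanishing to the remainder. The new point is the choice of the region. An element $Y$ defines a character of a small congruence subgroup of $G(\Q_p)$, hence a local system of rank one. By the geometric Sen theory of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC1,RC2}, it also defines a $1$-form at infinite level, which vanishes exactly above $\Fl^Y$. We show that, away from the zeros of this form, the local system is acyclic on small $p$-adic polydiscs. A neighborhood of the zeros is covered by $\dim\Fl^Y+1$ affinoids.

Several ideas come from elsewhere. Bounding cohomology by the zero locus of a $1$-form is the principle behind the generic vanishing theorem of Green and Lazarsfeld \cite{GL}. The acyclic sheaves on discs are those of Ramero's Fourier transform \cite{Ramero}. The affineness of the period map was discovered by Scholze \cite{Scholze-torsion} for Hodge type; to treat all Shimura data we use a theorem of Witaszek \cite{Witaszek}. The passage from characters of congruence subgroups to Whittaker models is due to Rodier \cite{Rodier} and to M\oe glin and Waldspurger \cite{MW}. Lan and Pan \cite{Lan-Pan} have used Sen theory to prove a vanishing theorem with $p$-adic coefficients. Our argument needs a compactification, and we do not prove the analogue of Theorem \ref{thm:intro-Wh} for Rapoport-Zink towers.

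The paper is organized as follows. Section 2 contains general results on the cohomology of analytic spaces. In Section 3 we recall the Sen operators of the Shimura tower and state the main theorem, which is proved in Section 4. In Section 5 we deduce the three theorems above.

\medbreak
\noindent\textbf{Convention}\quad Put $C=\mathbb{C}_p$, with $\lvert p\rvert=p^{-1}$. We fix an isomorphism $C\cong\mathbb{C}$ and identify $\Z_p(1)$ with $\Z_p$. The letter $C'$ denotes a complete algebraically closed extension of $C$. Analytic spaces and their \'etale cohomology are those of \cite{Berkovich}, affinoids are strict, and we freely use the comparison with algebraic and singular cohomology. For a sheaf $\cG$ and a closed subset $S$, we write $\cG_S$ for the direct image of the restriction of $\cG$ to $S$.

\section{Complements on analytic spaces}
In this section $\Lambda$ is a finite field of characteristic $\ell\neq p$. For an integer $a$, let $\B_a$ be the closed $d$-dimensional polydisc of radius $\lvert p\rvert^a$. It is a group under addition, and its cohomology with coefficients in $\Lambda$ is that of a point.

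\begin{lem}\label{lem:Kummer}
 Consider $\B_a$ over $C'$, and let $m\ge 1$.
 \begin{enumerate}
  \item A torsor on $\B_a$ under a finite solvable group of order prime to $p$ is trivial.
  \item A $\Z/p^m$-torsor on $\B_a$ is trivial on $\B_{a+m+2}$.
  \item Let $\cL$ be a $\Lambda$-local system of rank one on $\B_a$ whose order divides $p^m$, and let $2b\ge m+2$. If $\cL$ is not constant on $\B_{a+b}$, then $R\Gamma(\B_{a+b},\cL)=0$.
 \end{enumerate}
\end{lem}

\begin{proof}
 The Picard group of $\B_a$ is trivial. So every cyclic torsor is the Kummer torsor of a unit, which we may take to be $u=1+f$ with $f(0)=0$ and $\lvert f\rvert<1$. Such a unit has roots of every order prime to $p$, which gives i). It has a $p^m$th root on any polydisc on which $\lvert f\rvert\le\lvert p\rvert^{m+2}$, which gives ii).

 For iii), let $l$ be the linear part of $f$. On $\B_{a+b}$ we have $\lvert f-l\rvert\le\lvert p\rvert^{2b}$, so $u/(1+l)$ is a $p^m$th power there. Thus $\cL|_{\B_{a+b}}$ is a direct summand of the direct image of $\Lambda$ from the covering $y^{p^m}=1+l$, and $l\neq 0$. Identify $\B_{a+b}$ linearly with the unit polydisc in such a way that $l=\alpha t_1$. The covering is then the product of a polydisc and $\{y\mid \lvert y^{p^m}-1\rvert\le\lvert\alpha\rvert\}$, and the latter is a finite disjoint union of closed discs. Hence $\cL|_{\B_{a+b}}$ has no cohomology in positive degrees. It has no sections because it is not constant.
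\end{proof}

\begin{cor}\label{cor:splitting}
 Let $\Pi_0\supset\Pi_1\supset\cdots$ be open normal subgroups of a profinite group $\Pi_0$. Assume that $\Pi_i/\Pi_{i+m}$ is abelian and killed by $p^m$ whenever $m\le i+1$. Then every $\Pi_0/\Pi_j$-torsor on $\B_a$ over $C'$ is trivial on $\B_{a+j+2\lceil\log_2(j+1)\rceil}$.
\end{cor}

\begin{proof}
 Reduce the structure group successively to $\Pi_1,\Pi_3,\Pi_7,\ldots,\Pi_j$, by applying Lemma \ref{lem:Kummer} ii) at each step.
\end{proof}

Let $\T=\{\lvert T\rvert=1\}$ be the unit circle over $C'$. Let $\widetilde{\T}\to\T$ be a torsor under a profinite group $\Pi$, and $f$ a uniform limit of analytic functions on its finite levels. Inequalities between functions are meant to hold at every point.

\begin{lem}\label{lem:torus}
 Let $\eta>0$.
 \begin{enumerate}
  \item If $\lvert\sigma f-f\rvert\le\eta$ for all $\sigma\in\Pi$, there is $f_0\in\cO(\T)$ with $\lvert f-f_0\rvert\le p^3\eta$.
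  \item Let $\kappa\colon\Pi\to\Z_p$ be a continuous homomorphism whose associated $\Z_p$-torsor is the Kummer torsor of $u\in\cO(\T)^\times$. Let $\alpha\in C'$. If $\lvert\sigma f-f-\alpha\kappa(\sigma)\rvert\le\eta$ for all $\sigma\in\Pi$, then $\lvert\alpha\dlog u/\dlog T\rvert\le p\eta$.
 \end{enumerate}
\end{lem}

\begin{proof}
 We use the pro-\'etale site of the adic space attached to $\T$. We have $H^0(\T,\widehat{\cO})=\cO(\T)$ and $H^1(\T,\widehat{\cO})=\Omega^1(\T)$, and the Kummer class of $u$ corresponds to $\dlog u$ (\cite[Proposition 3.23, Lemma 3.24]{Scholze-survey}). The module $H^1(\T,\widehat{\cO}^+)$ is almost isomorphic to $H^1(\Z_p,\cO_{C'}\langle T^{\pm 1/p^\infty}\rangle)$. This is the direct sum of $\cO_{C'}\langle T^{\pm1}\rangle$, generated by the Kummer class of $T$, and a module killed by $\zeta_p-1$ (\cite[Lemma 5.5]{Scholze-Hodge}). Therefore the kernel of
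 \[
  H^1(\T,\widehat{\cO}^+)\longrightarrow\Omega^1(\T)
 \]
 is killed by $p^2$, and its image lies in $\cO_{C'}\langle T^{\pm1}\rangle\dlog T$.

 Choose $\beta\in C'$ with $\eta\le\lvert\beta\rvert\le p\eta$. In case ii), the cocycle $\beta^{-1}(\sigma f-f-\alpha\kappa(\sigma))$ defines a class in $H^1(\T,\widehat{\cO}^+)$ with image $\pm\beta^{-1}\alpha\dlog u$. This gives the inequality. In case i), the class of $\beta^{-1}(\sigma f-f)$ lies in the kernel. Since $H^1_{\mathrm{cont}}(\Pi,\widehat{\cO}^+(\widetilde{\T}))$ injects into $H^1(\T,\widehat{\cO}^+)$, there is $f'$ with $\lvert f'\rvert\le 1$ and $p^2\beta^{-1}(\sigma f-f)=\sigma f'-f'$. Take $f_0=f-p^{-2}\beta f'$.
\end{proof}

\begin{prop}\label{prop:orbits}
 Let $U$ be a Hausdorff analytic space over $C$ with an action of $\B_a$, and $\cG$ a sheaf of $\Lambda$-modules on $U$. For $x\in U(C')$, denote by $o_x\colon\B_{a,C'}\to U$ the orbit map. If $R\Gamma(\B_{a,C'},o_x^*\cG)=0$ for all $C'$ and $x$, then $R\Gamma_c(U,\cG)=0$.
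\end{prop}

\begin{proof}
 Let $\mathrm{act},\mathrm{pr}\colon\B_a\times U\to U$ be the action and the projection. The stalks of $R\mathrm{pr}_!$ are given by the cohomology of the geometric fibers (\cite[Theorem 5.3.1]{Berkovich}), which are compact. Hence $R\mathrm{pr}_!\mathrm{act}^*\cG=0$ and $R\mathrm{pr}_!\mathrm{pr}^*\cG=\cG$. The two maps differ by an automorphism of $\B_a\times U$, so
 \[
  R\Gamma_c(U,\cG)\cong R\Gamma_c(\B_a\times U,\mathrm{pr}^*\cG)\cong R\Gamma_c(\B_a\times U,\mathrm{act}^*\cG)=0.\qedhere
 \]
\end{proof}

Let $E$ be a finite extension of $\Q_p$. Let $\overline{X}\to X^*$ be a birational morphism of normal projective $E$-schemes of pure dimension $d$. Let $X\subset X^*$ be a dense open subscheme over which it is an isomorphism; we also regard $X$ as a subscheme of $\overline{X}$. Let $\omega$ be a line bundle on $\overline{X}$ such that a positive power of $\omega$ is the pull-back of an ample line bundle on $X^*$.

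\begin{prop}\label{prop:affinoid}
 Let $S$ be a closed subset of $\overline{X}^{\mathrm{an}}$. Assume given a finite covering of $\overline{X}^{\mathrm{an}}$ by affinoid domains $V_\alpha$, and sections $f_{\alpha,0},\ldots,f_{\alpha,m}\in\omega(V_\alpha)$ without common zero, such that
 \[
  \lvert f_{\alpha,k}-f_{\beta,k}\rvert\le\lvert p\rvert\max_l\lvert f_{\alpha,l}\rvert\ \text{ on }V_\alpha\cap V_\beta,
  \qquad S\cap V_\alpha=\bigl\{\lvert f_{\alpha,0}\rvert=\max_l\lvert f_{\alpha,l}\rvert\bigr\}.
 \]
 Then $H^i_c(X_C^{\mathrm{an}},\Lambda_S)=0$ for $i>d$.
\end{prop}

\begin{proof}
 After subdividing $V_\alpha$, we may assume that one of the $f_{\alpha,k}$, say $\sigma_\alpha$, has maximal absolute value everywhere on $V_\alpha$. By Raynaud's theory, there is a flat projective model $\mathcal{X}$ of $\overline{X}$ over $\cO_E$ such that each $V_\alpha$ is the tube of an open subset of the special fiber $\mathcal{X}_s$. We take $\mathcal{X}$ normal. Then functions of absolute value at most $1$ on such a tube extend to the formal completion of $\mathcal{X}$.

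 Since $\lvert\sigma_\alpha/\sigma_\beta\rvert=1$, the $\sigma_\alpha$ generate a formal line bundle. It algebraizes to a model $\mathcal{M}$ of $\omega$ on $\mathcal{X}$. The $f_{\alpha,k}$ glue modulo $p$ to sections $\overline{f}_0,\ldots,\overline{f}_m$ which generate $\mathcal{M}|_{\mathcal{X}_s}$, and $S$ is the tube of $\{\overline{f}_0\neq 0\}$.

 Witaszek's theorem \cite[Theorem 1.1]{Witaszek} states that a line bundle on a proper scheme over an excellent base is relatively semiample, provided that this holds after inverting all primes and on each fiber of positive characteristic. Hence $\mathcal{M}$ is semiample. Let $\varphi\colon\mathcal{X}\to\mathcal{X}^*$ be the associated morphism with $\varphi_*\cO=\cO$. Then $\mathcal{M}^k=\varphi^*\mathcal{A}$ for some $k\ge 1$ and some ample $\mathcal{A}$, and the generic fiber of $\mathcal{X}^*$ is $X^*$.

 Let $\mathcal{X}_s\to W\to\mathcal{X}^*_s$ be the Stein factorization of $\varphi_s$. The section $\overline{f}_0^{\,k}$ descends to a section of an ample bundle on $W$, so its non-vanishing locus in $W$ is affine. The map $W\to\mathcal{X}_s^*$ is a finite homeomorphism, because $\varphi$ has connected fibers. By Chevalley's theorem, the image of this locus in $\mathcal{X}^*_s$ is an affine open subset. Therefore $S$ is the inverse image of an affinoid domain $V\subset X^{*,\mathrm{an}}$.

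 Finally, $S\cap X^{\mathrm{an}}$ is the complement in $V$ of a Zariski closed subspace $V'$ of dimension less than $d$. An affinoid over $C$ has no cohomology with coefficients in $\Lambda$ above its dimension (\cite[Theorem 7.3]{BM}, together with \cite[Corollary 3.2.2]{Huber}). The exact sequence of the pair $(V_C,V'_C)$ completes the proof.
\end{proof}

\section{Review of the Shimura tower}
Fix an embedding $G\subset\GL_r$, and a lattice $L\subset\g$ such that $L\subset p^2M_r(\Z_p)$ and $[L,L]\subset p^2L$. Put $K_n=\exp(p^nL)$ for $n\ge 0$. These groups are normal in $K_0$, and $K^pK_0$ is neat. For $m\le n+1$, the logarithm induces a group isomorphism $K_n/K_{n+m}\cong p^nL/p^{n+m}L$.

Put $X_n=\Sh_{K^pK_n,C}$. By our assumption on the center, $X_n\to X_0$ is a $K_0/K_n$-torsor. Let $\overline{X}_0$ be a smooth projective toroidal compactification of $X_0$ whose boundary is a strict normal crossings divisor. Let $\omega$ be its sheaf of logarithmic $d$-forms. A positive power of $\omega$ is the pull-back of an ample bundle on the Baily-Borel compactification $X_0^*$ (\cite[Proposition 3.4]{Mumford}). Denote by $\overline{X}_n$ the normalization of $\overline{X}_0$ in $X_n$. Each of these varieties is defined over a finite extension of $\Q_p$. We use the same symbols for their analytifications, and write $\overline{X}_\infty$ for the compact topological space $\varprojlim_n\lvert\overline{X}_n\rvert$.

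\begin{defn}
 A \emph{chart} is an affinoid domain $U\subset\overline{X}_0$ with coordinates $T_1,\ldots,T_d$, both defined over a finite extension of $\Q_p$. We require that $(T_1,\ldots,T_d)$ be \'etale in the sense of rigid geometry, and that $U^\circ=U\cap X_0$ be the locus $T_1\cdots T_d\neq 0$.

 Put $\Pi_n=p^n\Z_p^d\times K_n$. Let $Z_n$ be the normalization of $U$ in the $\Pi_0/\Pi_n$-torsor
 \[
  U^\circ[T_1^{1/p^n},\ldots,T_d^{1/p^n}]\times_{X_0}X_n\longrightarrow U^\circ.
 \]
 We write $Z$ for the tower $(Z_n)$, and $\widehat{\cO}(Z)$ for the completion of $\varinjlim_n\cO(Z_n)$ with respect to the supremum norm.
\end{defn}

We need the following facts from geometric Sen theory. Parts i) and ii) are the construction of the Sen operators of the representation $K_0\subset\GL_r(\Z_p)$ by the Tate-Sen method (\cite[Section 3]{BC}, \cite[Section 3]{Pan}, \cite[Sections 2 and 3]{RC1}). Part iii) is their computation by means of the Kodaira-Spencer isomorphism. It is due to Pan \cite[Section 4.2]{Pan} for modular curves and to Rodr\'iguez Camargo \cite[Section 4]{RC2} for arbitrary Shimura varieties.

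\begin{thm}\label{thm:Sen}
 The space $\overline{X}_0$ is covered by finitely many charts with the following properties.
 \begin{enumerate}
  \item For each chart there are an integer $n_1$, a matrix $g\in\GL_r(\widehat{\cO}(Z))$ and commuting matrices $\theta_1,\ldots,\theta_d\in M_r(\cO(Z_{n_1}))$ such that
  \begin{equation}\label{eq:Sen}
   \sigma g=k^{-1}\,g\,\exp(\gamma_1\theta_1+\cdots+\gamma_d\theta_d)\qquad\text{for }\sigma=(\gamma,k)\in\Pi_{n_1}.
  \end{equation}
  \item The matrices $\Theta_j=g\theta_jg^{-1}$ satisfy $\sigma\Theta_j=k^{-1}\Theta_jk$ for all $\sigma=(\gamma,k)\in\Pi_0$. The form $\sum_j\Theta_j\dlog T_j$ is independent of the chart.
  \item At each geometric point $z$ of $Z$, the matrices $\Theta_1(z),\ldots,\Theta_d(z)$ form a basis of $\n_x$ for a point $x=\pi_{\mathrm{HT}}(z)$ of $\Fl$.
 \end{enumerate}
\end{thm}

The resulting continuous $K_0$-equivariant map $\pi_{\mathrm{HT}}\colon\overline{X}_\infty\to\Fl$ is the Hodge-Tate period map.

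Put $L^\vee=\Hom(L,\Z_p)\subset\g^*$ and $R_n=\Z[1/p,\mu_{p^n}]$. For $Y\in L^\vee$ we define a character
\[
 \psi_{Y,n}\colon K_n\longrightarrow R_n^\times,\qquad k\longmapsto\psi\bigl(p^{-2n}Y(\log k)\bigr).
\]
This identifies $L^\vee/p^nL^\vee$ with the group of characters of $K_n/K_{2n}$. Let $\cL_Y$ be the local system of $R_n$-modules on $X_n$ attached to $\psi_{Y,n}$. Its dual is $\cL_{-Y}$.

We allow the level away from $p$ to vary as follows. Let $K'^p$ be any open normal subgroup of $K^p$ such that $K^p/K'^p$ is solvable of order prime to $p$. Put $X'_n=\Sh_{K'^pK_n,C}$, and denote the pull-back of $\cL_Y$ to $X'_n$ by the same symbol. Finally put $\varepsilon_n=\lvert p\rvert^{\lfloor n/5\rfloor}$.

Now we can state our main theorem.

\begin{thm}\label{thm:main}
 Let $\cY$ be an irreducible closed subvariety of $\g^*_C$, and $e$ the dimension of $\Fl^Y$ for a general point $Y$ of $\cY$. There are an integer $n_0$ and a polynomial $\Delta$ on $\g^*_C$, not identically zero on $\cY$, with the following property. Let $n\ge n_0$, and let $Y\in L^\vee\cap\cY$ satisfy $\lvert\Delta(Y)\rvert>\varepsilon_n$. Then, for every $K'^p$ as above and every $R_n$-algebra $\Lambda$, we have
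 \begin{align*}
  H^i_c\bigl(X'_n(\mathbb{C}),\cL_{\pm Y}\otimes\Lambda\bigr)&=0\quad\text{for } i>d+e,\\
  H^i\bigl(X'_n(\mathbb{C}),\cL_{\pm Y}\otimes\Lambda\bigr)&=0\quad\text{for } i<d-e.
 \end{align*}
\end{thm}

We will apply it in two cases: when $\cY$ is a point, and when $\cY=\g^*_C$.

\section{Proof of the main theorem}
Until the last paragraph of this section, $\Lambda$ is the quotient of $R_n$ by a maximal ideal, and we write $\cL_Y$ for $\cL_Y\otimes\Lambda$. We fix charts as in Theorem \ref{thm:Sen}. Each intersection of charts is again a chart, with the coordinates and the matrices $g,\theta_j$ of one of its members. We add these intersections to our finite list.

The phrase ``$n$ large'' and the constants in $O(\cdot)$ depend only on these data. In particular they are independent of $Y\in L^\vee$, of $K'^p$, of $\Lambda$, and of the geometric points considered.

We embed $\Fl$ in the projective space of lines in $\bigwedge^d\g_C$ by $x\mapsto\bigwedge^d\n_x$. Let $s=(s_i)$ be the homogeneous coordinates attached to a basis of $L$. Let $y_k(Y;s)$ be the coordinates of the contraction of $s$ with $Y$. They are bilinear in $Y$ and $s$, with integral coefficients. Put
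\[
 \lvert Y\rvert_x=\frac{\max_k\lvert y_k(Y;s)\rvert}{\max_i\lvert s_i\rvert},
\]
where $s$ represents $x$. This continuous function on $\Fl$ vanishes exactly on $\Fl^Y$.

\begin{defn}
 For $n\ge 1$ and $Y\in L^\vee$, let $S^{\le}$, $S^{\ge}$ and $S^{=}$ be the closed subsets of $\Fl$ defined by $\lvert Y\rvert_x\le\varepsilon_n$, $\lvert Y\rvert_x\ge\varepsilon_n$ and $\lvert Y\rvert_x=\varepsilon_n$, respectively.
\end{defn}

These sets are stable under $K_n$, since $K_n$ acts trivially on $L/p^nL$. Therefore their inverse images under $\pi_{\mathrm{HT}}$ come from closed subsets of $\overline{X}_n$. We use the same symbols for these subsets, and for their inverse images in $X'_m$ for $m\ge n$.

We first show that $S^\ge$ and $S^=$ carry no cohomology. On a chart $U$, the $\partial_j=T_j\,\partial/\partial T_j$ are commuting bounded derivations of $\cO(U)$. Hence, for some $a_0$, the series $\exp(\sum_jt_j\partial_j)$ defines an action of $\B_{a_0}$ on each of our charts. It satisfies $T_j(t\cdot x)=T_j(x)\exp(t_j)$, and so it preserves $U^\circ$. Put
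\[
 a'=\lceil 9n/8\rceil,\qquad a=\lfloor 7n/4\rfloor,\qquad n'=\lceil 3n/2\rceil.
\]
Let $x\in U^\circ(C')$, with orbit map $o_x\colon\B_{a_0,C'}\to U^\circ$. For $n$ large, Corollary \ref{cor:splitting} shows that
\begin{equation}\label{eq:split}
 o_x^*Z_n\text{ is trivial over }\B_{a'},\qquad o_x^*Z_{n'}\text{ is trivial over }\B_a.
\end{equation}
Choose any lift $\B_a\to Z_n$ of $o_x$; it extends to $\B_{a'}$. Let $\widetilde{\B}=\B_a\times_{Z_n}Z$, which is a $\Pi_n$-torsor over $\B_a$. Let $z$ be a $C'$-point of $\widetilde{\B}$ above the origin.

\begin{lem}\label{lem:constant}
 For $n$ large, each of the matrices $g$, $\theta_j$ and $\Theta_j$ differs on $\widetilde{\B}$ from its value at $z$ by $O(\lvert p\rvert^{n/2})$.
\end{lem}

\begin{proof}
 Let $z'$ be a geometric point of $\widetilde{\B}$, and $t\in\B_a$ its image. We enlarge $C'$ so that $z'$ is a $C'$-point. Consider the map
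 \[
  \T\longrightarrow\B_{a'},\qquad T\longmapsto(T-1)\,p^{a'-a}\,t.
 \]
 It sends $1$ to $0$ and $1+p^{a-a'}$ to $t$. Pull back the torsor $Z\to Z_n$ to $\T$. By \eqref{eq:Sen} we have $\sigma g-g=O(\lvert p\rvert^n)$ for $\sigma\in\Pi_n$. Thus Lemma \ref{lem:torus} i) gives $g=g_0+O(\lvert p\rvert^n)$ for some $g_0\in M_r(\cO(\T))$. Since $g_0=O(1)$, we have
 \[
  g_0(1+p^{a-a'})-g_0(1)=O(\lvert p\rvert^{a-a'}).
 \]
 As $a-a'\ge n/2$, the claim for $g$ follows. The same argument applies to $\theta_j$, which is invariant under $\Pi_n$. The claim for $\Theta_j$ follows because $g^{-1}$ is bounded.
\end{proof}

The next lemma is the key step.

\begin{lem}\label{lem:nontrivial}
 Let $n$ be large. If $\lvert Y\rvert_{\pi_{\mathrm{HT}}(z)}\ge\varepsilon_n$, then the pull-back of $\cL_Y$ under $\B_a\to Z_n\to\overline{X}_n$ is not constant.
\end{lem}

\begin{proof}
 The point $\pi_{\mathrm{HT}}(z)$ is represented by $s=\Theta_1(z)\wedge\cdots\wedge\Theta_d(z)$. By compactness, the $\Theta_j$ are bounded and the norm of $s$ is bounded away from $0$. Expanding the contraction of $s$ with $Y$, we find an index $j$ such that $\alpha=Y(\Theta_j(z))$ satisfies
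 \begin{equation}\label{eq:alpha}
  \varepsilon_n=O(\lvert\alpha\rvert).
 \end{equation}

 Assume that $\cL_Y$ is constant on $\B_a$. Pull back $\widetilde{\B}$ by the map $\T\to\B_a$ given by $t_j=p^aT$ and $t_i=0$ for $i\neq j$. By \eqref{eq:split}, the structure group of this torsor reduces to $\Pi_{n'}$. The $T_i$ with $i\neq j$ are constant on $\T$, and so is $\cL_Y$. We therefore get a subtorsor $\widetilde{\T}$ under the group
 \[
  \Pi=\bigl\{(\gamma,k)\in\Pi_{n'}\bigm|\gamma_i=0\text{ for }i\neq j,\ Y(\log k)\in p^{2n}\Z_p\bigr\}.
 \]
 The homomorphism $\gamma_j\colon\Pi\to\Z_p$ gives the Kummer torsor of $u=T_j(x)\exp(p^aT)$.

 Put $h=g\cdot g(z)^{-1}$, a matrix of functions on $\widetilde{\T}$. For $\sigma=(\gamma,k)\in\Pi$, equation \eqref{eq:Sen} reads
 \[
  \sigma h=k^{-1}\,h\,\exp\bigl(\gamma_j\,g(z)\theta_jg(z)^{-1}\bigr).
 \]
 Here $\log k$ and $\gamma_j$ are $O(\lvert p\rvert^{3n/2})$. By Lemma \ref{lem:constant}, both $h-1$ and $g(z)\theta_jg(z)^{-1}-\Theta_j(z)$ are $O(\lvert p\rvert^{n/2})$. Hence
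 \[
  \sigma h-h=-\log k+\gamma_j\Theta_j(z)+O(\lvert p\rvert^{2n}).
 \]
 Extend $Y$ to $M_r(\Q_p)$ by a fixed linear projection onto $\g$, and put $f=Y(h)$. Since $Y(\log k)\in p^{2n}\Z_p$, we obtain
 \[
  \sigma f-f-\alpha\gamma_j=O(\lvert p\rvert^{2n})\qquad\text{for all }\sigma\in\Pi.
 \]
 We have $\dlog u/\dlog T=p^aT$. So Lemma \ref{lem:torus} ii) gives $\lvert\alpha\rvert=O(\lvert p\rvert^{2n-a})=O(\lvert p\rvert^{n/4})$. For $n$ large this contradicts \eqref{eq:alpha}.
\end{proof}

\begin{prop}\label{prop:localization}
 For $n$ large and every $Y\in L^\vee$, the restriction map
 \[
  R\Gamma_c(X'_n,\cL_Y)\longrightarrow R\Gamma_c\bigl(X'_n,(\cL_Y)_{S^\le}\bigr)
 \]
 is an isomorphism.
\end{prop}

\begin{proof}
 By the Mayer-Vietoris sequence, it suffices to show that $R\Gamma_c(X'_n,(\cL_Y)_S)=0$ for $S=S^\ge$ and $S=S^=$. Let $\cG$ be the direct image of $(\cL_Y)_S$ on $X_0$. The sets $U^\circ$ form a finite closed covering of $X_0$ which is stable under intersection. So it is enough to prove that $R\Gamma_c(U^\circ,\cG)=0$ for every chart $U$. We apply Proposition \ref{prop:orbits} to the action of $\B_a$ on $U^\circ$.

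 Let $x\in U^\circ(C')$. By \eqref{eq:split} and Lemma \ref{lem:Kummer} i), the covering $X'_n\to X_0$ splits over $\B_{a'}$. Hence $o_x^*\cG$ is the direct sum of the sheaves $o^*((\cL_Y)_S)$, where $o\colon\B_a\to X'_n$ runs through the lifts of $o_x$.

 Fix such a lift, project it to $X_n$, and lift the result to $Z_n$. By Lemma \ref{lem:constant}, the vector $\Theta_1\wedge\cdots\wedge\Theta_d$ varies on $\widetilde{\B}$ by $O(\lvert p\rvert^{n/2})$, and its norm is bounded away from $0$. For $n$ large this variation is smaller than $\varepsilon_n$ times the norm. Thus $o(\B_a)$ is either disjoint from $S$ or contained in $S$. In the first case the summand is zero. In the second case it is $o^*\cL_Y$, which is not constant by Lemma \ref{lem:nontrivial}. This local system extends to $\B_{a'}$ with order dividing $p^n$, and $2(a-a')\ge n+2$. By Lemma \ref{lem:Kummer} iii), it has no cohomology on $\B_a$.
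\end{proof}

Next we bound the cohomology of $S^\le$. We call a subset of $\Fl$ \emph{standard} if it has the form
\[
 \bigl\{\lvert f_0\rvert=\max_k\lvert f_k\rvert\bigr\},
\]
where $f_0,\ldots,f_m$ are homogeneous polynomials in $s$ of the same positive degree, without common zero on $\Fl$. The intersection of two standard sets is standard, as one sees by taking the products $f_kf'_l$.

\begin{prop}\label{prop:standard}
 Let $S\subset\Fl$ be standard. For all sufficiently large $N$, the set $\pi_{\mathrm{HT}}^{-1}(S)$ comes from a closed subset of $\overline{X}_N$, and $H^i_c(X'_N,\Lambda_S)=0$ for $i>d$.
\end{prop}

\begin{proof}
 We first observe that a function $f\in\widehat{\cO}(Z)$ which is invariant under $\Z_p^d$ can be approximated, locally on $\overline{X}_\infty\times_{\overline{X}_0}U$, by functions of finite level. Let $w=(w_N)$ be a point of this space, $z$ a point of $Z$ above it, and $\eta>0$. The value $f(z)$ is fixed by the decomposition group of $z$ in $\Z_p^d$. By the Ax-Sen-Tate theorem \cite{Ax}, it lies in the completion of the union of the residue fields $\mathcal{H}(w_N)$. So for some $N$ there is a function $f'$ on an affinoid neighborhood of $w_N$ in $\overline{X}_N\times_{\overline{X}_0}U$ with $\lvert f-f'\rvert(z)<\eta$. By density, $f'$ and the neighborhood may be taken to be defined over a finite extension of $\Q_p$. The function $\lvert f-f'\rvert$ is continuous and invariant under $\Z_p^d$. Hence the inequality holds above a neighborhood of $w$.

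 Let $f_0,\ldots,f_m$ be polynomials of degree $b$ that define $S$. By Theorem \ref{thm:Sen}, the expressions
 \[
  F_k=f_k(\Theta_1\wedge\cdots\wedge\Theta_d)\,(\dlog T_1\wedge\cdots\wedge\dlog T_d)^{b}
 \]
 are invariant under $\Z_p^d$, independent of the chart, and without common zero. Since $\overline{X}_\infty$ is compact, the observation above gives the following for all large $N$. There are a finite covering of $\overline{X}_N$ by affinoid domains $V_\alpha$ and sections $f_{\alpha,k}\in\omega^b(V_\alpha)$, all defined over a finite extension of $\Q_p$, such that
 \[
  \lvert f_{\alpha,k}-F_k\rvert\le\lvert p\rvert\max_l\lvert F_l\rvert\quad\text{above }V_\alpha.
 \]
 Above $V_\alpha$, the set $\pi_{\mathrm{HT}}^{-1}(S)$ is then defined by $\lvert f_{\alpha,0}\rvert=\max_l\lvert f_{\alpha,l}\rvert$. It remains to apply Proposition \ref{prop:affinoid} to the normalizations of $\overline{X}_0$ and $X_0^*$ in $X'_N$.
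\end{proof}

The coordinates $s_i$ define a reduction map from the analytic space $\Fl$ to a projective space over $\overline{\F}_p$.

\begin{lem}\label{lem:dimension}
 Let $\cY$ and $e$ be as in Theorem \ref{thm:main}. There is a polynomial $\Delta$, not identically zero on $\cY$, with the following property. If $Y\in L^\vee\cap\cY$ and $\lvert\Delta(Y)\rvert>\varepsilon_n$, then the reduction of $S^\le$ is contained in a closed subvariety of dimension at most $e$.
\end{lem}

\begin{proof}
 Take the homogeneous coordinate ring of $\Fl$ over the function field of $\cY$, and divide it by the forms $y_k$. The resulting graded ring has dimension $e+1$. Hence any set $s_J$ of $e+2$ of the coordinates satisfies a non-zero homogeneous relation in it. After clearing denominators, we get identities
 \[
  P_J(Y;s_J)=\sum_kQ_{J,k}(Y;s)\,y_k(Y;s)
 \]
 on the product of $\cY$ and the cone over $\Fl$. Here $P_J$ and $Q_{J,k}$ are polynomials with coefficients in $\cO_C$, and $P_J$ is homogeneous in $s_J$. Moreover, some coefficient $\Delta_J(Y)$ of $P_J$, regarded as a polynomial in $s_J$, is not identically zero on $\cY$. Put $\Delta=\prod_J\Delta_J$.

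 Suppose that $\lvert\Delta(Y)\rvert>\varepsilon_n$. Then every $P_J(Y;\,\cdot\,)$ has Gauss norm greater than $\varepsilon_n$. On the other hand, let $s$ represent a point of $S^\le$, with $\max_i\lvert s_i\rvert=1$. Then $\lvert P_J(Y;s_J)\rvert\le\varepsilon_n$. Divide $P_J(Y;\,\cdot\,)$ by a coefficient of maximal absolute value, and reduce it. We obtain a non-zero homogeneous polynomial in $s_J$ which vanishes on the reduction of $S^\le$. On the subvariety defined by these polynomials, any $e+2$ homogeneous coordinates are algebraically dependent. So its dimension is at most $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Take $\Delta$ as in Lemma \ref{lem:dimension}, and $n_0$ such that Proposition \ref{prop:localization} holds for $n\ge n_0$. Let $n$ and $Y$ be as in the theorem. Note that $Y$ and $-Y$ define the same set $S^\le$.

 By Lemma \ref{lem:dimension}, there are linear forms $l_0,\ldots,l_e$ in $s$, with coefficients in $\cO_C$, whose reductions have no common zero on the reduction of $S^\le$. Thus $S^\le$ is the union of the $e+1$ standard sets
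 \[
  S_j=\bigl\{\lvert l_j\rvert\ge\lvert s_i\rvert\text{ and }\lvert l_j\rvert\ge\lvert p^{-\lfloor n/5\rfloor}y_k(Y;s)\rvert\text{ for all }i,k\bigr\},\qquad 0\le j\le e.
 \]
 Choose $N\ge 2n$ such that Proposition \ref{prop:standard} applies to all intersections of the $S_j$. The \v{C}ech spectral sequence gives $H^i_c(X'_N,\Lambda_{S^\le})=0$ for $i>d+e$.

 The group $K_n/K_N$ is a $p$-group. Hence $\cL_{\pm Y}$ is a direct summand of the direct image of $\Lambda$ under $X'_N\to X'_n$, and $H^i_c(X'_n,(\cL_{\pm Y})_{S^\le})=0$ for $i>d+e$. By Proposition \ref{prop:localization}, we get $H^i_c(X'_n,\cL_{\pm Y})=0$ for $i>d+e$. Poincar\'e duality then gives $H^i(X'_n,\cL_{\pm Y})=0$ for $i<d-e$.

 This proves the theorem when $\Lambda$ is the residue field of $R_n$ at a maximal ideal. Over $R_n$, the complexes $R\Gamma_c(X'_n(\mathbb{C}),\cL_{\pm Y})$ and $R\Gamma(X'_n(\mathbb{C}),\cL_{\pm Y})$ are perfect, and their formation commutes with extension of scalars. The Tor-amplitude of a perfect complex is detected at the maximal ideals. The case of general $\Lambda$ follows.
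\end{proof}

\section{Applications}
We begin with degenerate Whittaker models. Let $\nu$ and $Y$ be as in the introduction.

\begin{thm}\label{thm:Whittaker}
 For every $\Z[1/p,\mu_{p^\infty}]$-algebra $\Lambda$, we have $\Wh_{\nu,Y}(H^i_{\Sh})=0$ for $i<d-\dim\Fl^Y$, and $\Wh_{\nu,Y}(H^i_{\Sh,c})=0$ for $i>d+\dim\Fl^Y$.
\end{thm}

\begin{proof}
 Choose the lattice $L$ so that $L=\bigoplus_jL_j$ with $L_j\subset\g_j$. Put $N=\exp(\g_{\ge 2})$. Let $\pi$ be a smooth representation of $G(\Q_p)$ over $\Lambda$, and $v\in\pi$ a vector with non-zero image in $\Wh_{\nu,Y}(\pi)$. Take $b\ge 0$ such that $K_b$ fixes $v$ and $Y'=p^{2b}Y$ lies in $L^\vee$. We claim that $\psi_{Y',n}$ occurs in $\pi$ for every $n\ge b$.

 Put $v_n=\nu(p^{n-b})v$. This vector is fixed by $\exp(\bigoplus_jp^{b+j(n-b)}L_j)$, and hence by the set $\exp(p^nL_{\le 1})$. The character $\psi_{Y',n}$ is trivial on this set. Moreover, $v_n$ has non-zero image in the coinvariants of $N$ for the character $u\mapsto\psi(p^{-2n}Y'(\log u))$, which agrees with $\psi_{Y',n}$ on $K_n\cap N$. The product map
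 \[
  (K_n\cap N)\times\exp(p^nL_{\le 1})\longrightarrow K_n
 \]
 is bijective modulo each $K_m$, so it preserves the normalized measures. Therefore
 \[
  \int_{K_n}\psi_{Y',n}(k)^{-1}\,kv_n\,dk=\int_{K_n\cap N}\psi_{Y',n}(u)^{-1}\,uv_n\,du.
 \]
 The right hand side has the same image as $v_n$ in the coinvariants, so it is non-zero. This proves the claim.

 Since $K_n$ is pro-$p$, the $\psi_{Y',n}$-eigenspace of $H^i_{\Sh}$ is $H^i(X_n(\mathbb{C}),\cL_{\pm Y'}\otimes\Lambda)$ for one of the two signs, and similarly with compact supports. Apply Theorem \ref{thm:main} to $\cY=\{Y'\}$. As $\Delta(Y')\neq 0$, these eigenspaces vanish in the stated degrees for all large $n$. The theorem follows from the claim.
\end{proof}

\begin{rem}
 For Siegel threefolds, $\Fl$ is the variety of Lagrangian planes in a symplectic space of dimension $4$. The locus $\Fl^Y$ is a point if $Y$ is regular nilpotent, and a curve if $Y$ lies in one of the two other non-zero nilpotent orbits. The distance $1$ from the middle degree matches the three degrees that appear in \cite{Ito-Mieda}.
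\end{rem}

Next assume that $G_{\Q_p}$ is the product of a split torus and groups $\Res_{F_v/\Q_p}\GL_{h_v}$. Let $\Lambda$ be an algebraically closed field of characteristic different from $p$. We recall the classification of Zelevinsky and Vign\'eras (\cite[Sections 6 and 8]{Zelevinsky}, \cite[V.9]{Vigneras}; see also \cite{MS}). The irreducible representations of $\GL_h(F_v)$ are the $Z(\mathfrak{s})$, where $\mathfrak{s}$ is a multiset of segments of supercuspidal representations. The supercuspidal support of $Z(\mathfrak{s})$ is the union of the segments. Let $\lambda(\mathfrak{s})$ be the partition of $h$ to which a segment of $k$ representations of $\GL_t(F_v)$ contributes $t$ parts equal to $k$. Then $\Wh_{\nu,Y}(Z(\mathfrak{s}))\neq 0$, where $\nu$ is the sum of the positive coroots and $Y$ is a suitable nilpotent element whose Jordan type is the transpose of $\lambda(\mathfrak{s})$.

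\begin{thm}\label{thm:GL}
 \leavevmode
 \begin{enumerate}
  \item Let $\pi$ be an irreducible representation of $G(\Q_p)$ with components $Z(\mathfrak{s}_v)$, and put $\boldsymbol\lambda=(\lambda(\mathfrak{s}_v))$. If $\pi$ is a subquotient of $H^i_{\Sh}$, then $i\ge d-r(\boldsymbol\lambda)$. If it is a subquotient of $H^i_{\Sh,c}$, then $i\le d+r(\boldsymbol\lambda)$.
  \item Let $K$ and $\m$ be as in Theorem \ref{thm:intro-GL}. Then $H^i(\Sh_K,\overline{\F}_\ell)_\m=0$ for $i<d-r(\m)$, and $H^i_c(\Sh_K,\overline{\F}_\ell)_\m=0$ for $i>d+r(\m)$.
 \end{enumerate}
\end{thm}

\begin{proof}
 i) The functor $\Wh_{\nu,Y}$ is exact. So by Theorem \ref{thm:Whittaker} it suffices to show the following: if the Jordan type of a nilpotent matrix $Y$ is the transpose of $\lambda$, then the variety of $Y$-stable subspaces of dimension $a$ has dimension at most $r(\lambda,a)$.

 Over $\F_q$, consider the stable subspaces on which the Jordan type of $Y$ is the transpose of a partition $(b_i)$ of $a$. Necessarily $b_i\le\lambda_i$. By Birkhoff's formula \cite{Birkhoff}, the number of these subspaces is
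 \[
  \prod_iq^{b_{i+1}(\lambda_i-b_i)}\binom{\lambda_i-b_{i+1}}{b_i-b_{i+1}}_{\!q}.
 \]
 This is a polynomial in $q$ of degree $\sum_ib_i(\lambda_i-b_i)$. Since $b_i(\lambda_i-b_i)$ is the sum of the first $b_i$ terms of the list $\lambda_i-1,\lambda_i-3,\ldots$, the degree is at most $r(\lambda,a)$. The variety is defined over $\Z$, so the bound on its dimension holds in characteristic $0$ as well.

 ii) Assume that $H^i(\Sh_K,\overline{\F}_\ell)_\m\neq 0$. By the Hochschild-Serre spectral sequence, $H^{i-j}(K_p,H^j_{\Sh})_\m\neq 0$ for some $j\le i$. The representation $H^j_{\Sh}$ is admissible, hence a union of subrepresentations of finite length. So it has an irreducible subquotient $\pi$ such that
 \[
  \mathrm{Ext}^{i-j}_{G(\Q_p)}\bigl(\text{c-Ind}_{K_p}^{G(\Q_p)}\mathbf{1},\pi\bigr)_\m=H^{i-j}(K_p,\pi)_\m\neq 0.
 \]
 The Bernstein center of $\GL_{h_v}(F_v)$ acts on this group in the same way through either argument. Its action on the first argument is by spherical Hecke operators. Therefore it acts by the same character on $\pi$ and on the spherical vector of the principal series attached to $\m$. This character determines the supercuspidal support (\cite[Section 12]{Helm}). Thus the segments of $\mathfrak{s}_v$ divide the Satake parameters of $\m$ into strings, and i) gives $i\ge j\ge d-r(\m)$.

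 The assertion for compact supports follows by Poincar\'e duality, because inverting the Satake parameters does not change $r(\m)$.
\end{proof}

Finally we return to an arbitrary Shimura datum, and use the notation of Theorem \ref{thm:intro-growth}. That theorem follows by applying the next one to a prime divisor of $N$, or to two of them if $N$ is not a prime power.

\begin{thm}\label{thm:growth}
 Let $p$ be a prime divisor of $N$. There are $c,\delta>0$ such that
 \[
  \dim H^i(M_m,\F_\ell)\le c\,N^{-\delta m}v_m\quad(i<d),\qquad
  \log\bigl\lvert H^i(M_m,\Z[1/p])_{\tors}\bigr\rvert\le c\,N^{-\delta m}v_m\quad(i\le d)
 \]
 for all $m\ge 2$ and all primes $\ell\neq p$. In the compact case, the first bound holds for all $i\neq d$ and the second for all $i$.
\end{thm}

\begin{proof}
 We may assume that $m$ is large. Take $L=\g\cap p^2M_r(\Z_p)$, $K^p=K(N)^p$ and $K'^p=K(N^m)^p$. The quotient $K^p/K'^p$ is nilpotent of order prime to $p$. The group $K(N^m)_p$ equals $K_{2n}$ or $K_{2n-1}$ for some $n\ge m/2-1$. So the cohomology of $M_m$ is a direct summand of that of $X'_{2n}$, once $p$ is inverted. Let $D$ be the degree of $X'_n\to X_0$. Then $p^{n\dim G}D=O(v_m)$. We have
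 \begin{equation}\label{eq:decomposition}
  R\Gamma(X'_{2n}(\mathbb{C}),R_n)=\bigoplus_{Y\in L^\vee/p^nL^\vee}R\Gamma(X'_n(\mathbb{C}),\cL_Y).
 \end{equation}

 Apply Theorem \ref{thm:main} to $\cY=\g^*_C$. A regular semisimple element lies in only finitely many parabolic subalgebras, so $e=0$. Call a class in $L^\vee/p^nL^\vee$ \emph{good} if it has a representative with $\lvert\Delta(Y)\rvert>\varepsilon_n$, and \emph{bad} otherwise. For a good class, the summand in \eqref{eq:decomposition} has Tor-amplitude in degrees $\ge d$. In the compact case it is a projective module placed in degree $d$. Hence the good classes contribute nothing to the quantities in the theorem.

 Let us count the bad classes. If $\Delta$ is constant, there are none for large $n$. Otherwise let $b$ be its degree. After a $\Q_p$-linear change of coordinates, $\Delta$ is a constant multiple of a polynomial which is monic of degree $b$ in the first coordinate. Fix the other coordinates. Then the condition $\lvert\Delta(Y)\rvert\le\varepsilon_n$ confines the first one to $b$ discs of radius $O(\varepsilon_n^{1/b})$. So the number of bad classes is $O(\varepsilon_n^{1/b}p^{n\dim G})$.

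 It remains to bound the contribution of a single class. The space $X_0(\mathbb{C})$ has the homotopy type of a finite simplicial complex. Hence $R\Gamma(X'_n(\mathbb{C}),\cL_Y)$ is computed by a complex of free $R_n$-modules of rank $O(D)$. Each row of each differential has $O(1)$ non-zero entries, and these are roots of unity. In particular, the cohomology over $\overline{\F}_\ell$ has dimension $O(D)$. This gives
 \[
  \dim H^i(M_m,\F_\ell)=O\bigl(\varepsilon_n^{1/b}p^{n\dim G}D\bigr)=O(\varepsilon_n^{1/b}v_m).
 \]

 For the torsion we use the standard determinant estimate (cf.\ \cite{Soule}). Put $\varphi=[\Q(\mu_{p^n}):\Q]$. The torsion of $H^i(X'_n(\mathbb{C}),\cL_Y)$ is that of the cokernel of a differential. Over the Dedekind domain $R_n$, its order divides the norm of any non-zero minor of maximal size. Such a minor is an algebraic integer, and all its conjugates have absolute value at most $\exp(O(D))$. So the logarithm of the order is $O(\varphi D)$. On the other hand, $R_n$ is free of rank $\varphi$ over $\Z[1/p]$. By \eqref{eq:decomposition} we obtain
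 \begin{align*}
  \log\bigl\lvert H^i(X'_{2n}(\mathbb{C}),\Z[1/p])_{\tors}\bigr\rvert
  &=\frac{1}{\varphi}\sum_{Y\text{ bad}}\log\bigl\lvert H^i(X'_n(\mathbb{C}),\cL_Y)_{\tors}\bigr\rvert\\
  &=O(\varepsilon_n^{1/b}v_m).
 \end{align*}
 Since $\varepsilon_n=O(p^{-m/10})$, the theorem follows.
\end{proof}

\end{document}
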